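# Generation of Triple Junctions in the Vector-Valued Allen–Cahn Equation and Convergence to Multiphase Curvature Flow with 90°-Contact Angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vector-valued Allen–Cahn equation with Neumann boundary condition in a smooth bounded planar domain. For a class of symmetric triple-well potentials, including the standard quartic one, we start from a generic smooth datum that does not depend on $\varepsilon$. We prove that a network of interfaces forms within a time of order $\varepsilon^2|\log\varepsilon|$. It then moves by curvature, with 120° triple junctions and 90°-contact angle, for as long as a classical limit flow exists. The junctions may be created with angles far from 120°. The convergence theorem for the second stage needs no symmetry and holds for all smooth triple-well potentials with nondegenerate wells and strict triangle inequality. It rests on a relative energy with Gaussian weights, calibrated by the normal coordinates of the negatively curved metric in which self-expanders are geodesics.

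## 1 Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded smooth domain with outer unit normal $N$, and let $\varepsilon>0$ be small. We study solutions $u_\varepsilon:\overline\Omega\times[0,T]\to\mathbb R^m$ of the problem (vAC),

$$
\begin{aligned}
\partial_tu_\varepsilon-\Delta u_\varepsilon+\varepsilon^{-2}\nabla W(u_\varepsilon)&=0&&\text{in }\Omega\times(0,T),\\
\partial_Nu_\varepsilon&=0&&\text{on }\partial\Omega\times(0,T),\\
u_\varepsilon|_{t=0}&=u_{0,\varepsilon}&&\text{in }\Omega .
\end{aligned}
$$

The minima of $W$ represent the phases, and solutions decrease the energy

$$E_\varepsilon(u)=\int_\Omega\frac\varepsilon2|\nabla u|^2+\frac1\varepsilon W(u)\,dx .$$

The formal analysis of Rubinstein, Sternberg, Keller [25] and Bronsard, Reitich [6] predicts two stages. At first the reaction term drives $u_\varepsilon$ to the minima of $W$ and leaves a network of thin layers, which branches at triple junctions. Afterwards this network moves by curvature. It satisfies Herring's condition at the junctions and meets $\partial\Omega$ at a right angle. This paper justifies both stages.

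*The Potential $W$.* The following is assumed throughout.

**Definition 1.1.** The potential $W:\mathbb R^m\to[0,\infty)$ is smooth and has exactly $P\ge2$ zeros $a_1,\dots,a_P$, at which $D^2W$ is positive definite. For large $|u|$ it satisfies $u\cdot\nabla W(u)\ge0$. Let $d_W$ be the distance of the metric $2W|du|^2$, and let $\sigma_{ij}=d_W(a_i,a_j)$ be the surface tensions. We require $\sigma_{ij}=|q_i-q_j|$ for some affinely independent points $q_1,\dots,q_P\in\mathbb R^{P-1}$.

The last condition is void for $P=2$ and is the strict triangle inequality for $P=3$. It holds for every $P$ if the surface tensions are equal.

*Rigorous Results on the Sharp Interface Limit.* For the scalar equation both stages are understood, see Chen [7], de Mottoni, Schatzman [24], Soner [27] and Alfaro, Hilhorst, Matano [1]. Their analysis of the first stage uses the scalar maximum principle.

For systems, Moser [23] proves convergence with boundary contact for transitions between two phases, so junctions are excluded. Laux, Simon [18] allow junctions but assume that the energies converge. Fischer, Marveggio [14] obtain unconditional convergence with a rate in two and three dimensions. Their structural hypothesis excludes all $C^2$ potentials with nondegenerate wells. Laux, Takasao [19] obtain a global Brakke flow for a specially designed $\varepsilon$-dependent potential. For general potentials in the plane, Dai, Fu, Wang, Wang [8] extend the elliptic theory of Bethuel [4] and describe the limit energy. It may contain a tangential defect, and then the limit is not identified as curvature flow.

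All these results for systems start from data of bounded energy, in which the layers are already present. A smooth datum independent of $\varepsilon$ that takes values away from the wells has energy of order $1/\varepsilon$. Moreover, the junctions it generates usually violate Herring's condition. The curvature of the limit flow is then of order $t^{-1/2}$, and the stability estimates of [11], [14] would have a non-integrable Gronwall factor $C/t$. We obtain the following results:

- Convergence for well-prepared data and every potential in Definition 1.1, where the initial network may violate the angle conditions. See Section 1.1.
- Generation of the network from $\varepsilon$-independent data, followed by convergence. See Section 1.2.

To our knowledge, the second result is the first of its kind with triple junctions.

*The Method.* We first pass to the limit $\varepsilon\to0$. Then we compare the limit with the classical flow by the relative energy method of Fischer, Hensel, Laux, Simon [11], a dynamic version of paired calibrations [20]. We also use ideas from [13] and, at the boundary, from [16]. A factor $C/t$ was overcome for a shrinking circle in [12] by shifting the classical solution. Our argument is different.

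Near an initial junction the classical flow resembles a self-expander, which is a geodesic network for the metric $e^{|y|^2/2}|dy|^2$, see [26], [22]. The corresponding weighted length appears in the monotonicity formula of [17] and in the relative entropies of [10], [3]. Three observations make it effective here. The defect of equipartition has the favourable sign in this formula. Normal coordinates at the junction provide a global calibration, with strict decay. Finally, the ordinary relative energy tolerates a Gaussian weight that grows faster than $e^{|y|^2/4}$, which absorbs the localization error.

*The Limit Problem and Notation.* A partition is a map $q\in BV(\Omega;\{q_1,\dots,q_P\})$. Its weighted length is $L(q)=|Dq|(\Omega)$, and $a(q)$ is the map that equals $a_i$ where $q=q_i$.

**Definition 1.2 (Classical Flow).** Let $\bar q(t)$, $t\in[0,T]$, be partitions with closed interfaces $\Gamma_{ij}(t)$, whose union is $\Gamma(t)$. Let $\bar n_{ij}$ be the normal from phase $i$ to phase $j$. We call $\bar q$ a *classical flow* if the following holds for some finite set $\mathcal V\subset\overline\Omega$ of *vertices*.

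1. On $\overline\Omega\times[0,T]\setminus(\mathcal V\times\{0\})$ the network consists of smoothly evolving embedded curves, whose normal velocity $V$ equals their curvature $H$. The curves meet only at triple junctions of three different phases in $\Omega$, where
$$\sigma_{ij}\bar n_{ij}+\sigma_{jk}\bar n_{jk}+\sigma_{ki}\bar n_{ki}=0.$$
They end only at such junctions or on $\partial\Omega$, which they meet at a right angle.
2. For $x_*\in\mathcal V$ the flows $\lambda^{-1}(\Gamma(\lambda^2t)-x_*)$ converge as $\lambda\to0$ to a self-expanding flow $\sqrt t\,\Sigma$ coming out of distinct half-lines. The convergence is smooth on compact subsets of $\mathbb R^2\times[0,\infty)\setminus\{(0,0)\}$. If $x_*\in\Omega$, then $\Sigma$ is a triod or one complete curve. If $x_*\in\partial\Omega$, then $\Sigma$ is one curve in the tangent half-plane, starting on its boundary.

**Remark 1.3.** As in [23], the existence of the limit flow is a hypothesis of our theorems. For equal surface tensions and smooth initial arcs meeting at arbitrary nonzero angles, Lira, Mazzeo, Pluda, Sáez [21] construct short-time solutions with the asymptotics in 2., refining [17]. This covers networks that stay away from $\partial\Omega$. Their proof is written for fixed end points, and they note that it extends to other boundary conditions.

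*Structure of the paper.* The main results are stated in Sections 1.1 and 1.2, and Section 2 fixes notation. The limit measures are analyzed in Section 3 and the calibrations are constructed in Section 4. Section 5 solves the model problem at a vertex. Section 6 treats the initial layer. Section 7 contains the difference estimate and the proofs of the convergence theorems.

### 1.1 Result for Well-Prepared Data

**Theorem 1.4 (Convergence from Networks with Arbitrary Angles).** *Let $W$ be as in Definition 1.1 and let $\bar q$ be a classical flow on $[0,T]$. Let $u_{0,\varepsilon}\in H^1(\Omega)^m$ be uniformly bounded, with*
$$u_{0,\varepsilon}\to a(\bar q(0))\ \text{ in }L^1(\Omega),\qquad E_\varepsilon(u_{0,\varepsilon})\to L(\bar q(0)).$$
*Then the solutions of (vAC) satisfy*
$$\lim_{\varepsilon\to0}\ \sup_{t\in[0,T]}\Big(\|u_\varepsilon(t)-a(\bar q(t))\|_{L^1(\Omega)}+|E_\varepsilon(u_\varepsilon(t))-L(\bar q(t))|\Big)=0.\tag{1.1}$$

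**Corollary 1.5 (Passage through Singular Times).** *Let $\bar q:[0,T]\to L^1$ and $L(\bar q)$ be continuous, and let $0=t_0<\dots<t_K=T$. Suppose that each $\bar q(t_{k-1}+\cdot)$ is a classical flow on $[0,T']$ for all $T'<t_k-t_{k-1}$. Then Theorem 1.4 holds for $\bar q$.*

**Remark 1.6.**

1. *Interpretation.* No symmetry of $W$ is needed. The connections between the wells need not be unique or nondegenerate, and nothing is assumed about the profile of a junction. On the other hand, we obtain no rate of convergence.
2. *Topological changes.* Corollary 1.5 covers the disappearance of a grain, provided the remaining network is continued by a classical flow. Vertices with four or more arcs are excluded. From these the classical flow itself is not unique in general [21].

### 1.2 Result for Data Independent of $\varepsilon$

Here $m=2$ and $P=3$. The wells form an equilateral triangle centred at $0$, and $W$ is invariant under its symmetry group, as in [23]. We write $\sigma$ for the common surface tension, $Y_k=\{-sa_k:s>0\}$, and $Y=\{0\}\cup Y_1\cup Y_2\cup Y_3$.

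**Definition 1.7.** Such a potential is *admissible* if the following holds.

1. Its critical points are nondegenerate. They are the wells, a local maximum at $0$, and one saddle on each $Y_k$.
2. There is a closed convex set $K\not\ni a_3$ that is positively invariant for $\dot u=-\nabla W(u)$ and contains the unstable manifold of the saddle on $Y_3$. Every nonconstant solution $\theta:\mathbb R\to K$ of $\theta''=\nabla W(\theta)$ with finite energy $\int\frac12|\theta'|^2+W(\theta)$ connects $a_1$ and $a_2$ and has energy $\sigma$.

A datum $u_0\in C^\infty(\overline\Omega)^2$ with $\partial_Nu_0=0$ is *generic* if its zeros are nondegenerate and lie in $\Omega$, and $u_0$ is transversal to each $Y_k$ on $\overline\Omega$. We set $\bar q_0=q_i$ where $u_0$ lies in the component of $\mathbb R^2\setminus Y$ that contains $a_i$.

**Theorem 1.8 (Generation and Motion of Triple Junctions).** *Let $W$ be admissible, let $u_0$ be generic, and let $u_\varepsilon$ solve (vAC) with $u_{0,\varepsilon}=u_0$. Let $\bar q$ be a classical flow on $[0,T]$ with $\bar q(0)=\bar q_0$. Then there is $K_0>0$ such that, with $t_\varepsilon=K_0\varepsilon^2|\log\varepsilon|$,*
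$$\lim_{\varepsilon\to0}\ \sup_{t\in[t_\varepsilon,T]}\Big(\|u_\varepsilon(t)-a(\bar q(t))\|_{L^1(\Omega)}+|E_\varepsilon(u_\varepsilon(t))-L(\bar q(t))|\Big)=0.$$

**Remark 1.9.**

1. *Interpretation.* The generated network is $\Gamma_0=u_0^{-1}(Y)$. Each zero of $u_0$ creates a triple junction, whose angles are determined by $\nabla u_0$. They become 120° immediately. Among smooth data with $\partial_Nu_0=0$, the generic ones are open, and they are dense by Sard's theorem.
2. *The second condition on $W$.* It ensures that the generated layers have minimal energy. The closed sector spanned by $a_1,a_2$ always has the properties in its first sentence. So it suffices that all finite-energy connections in this sector are minimal.
3. *Example.* Identify $\mathbb R^2$ isometrically with the plane $c_1+c_2+c_3=1$, and let $W=\sum_ic_i^2(1-c_i)^2$, cf. [5]. The critical points are the permutations of $(x,x,1-2x)$ with $x\in\{0,\frac13,\frac12\}$, and a direct computation gives 1. The edge $K=[a_1,a_2]$ is invariant, and on it the equation for $\theta$ is scalar. The inequality $\sqrt{2W}\,|\dot c|\ge\sqrt2\sum_i|c_i(1-c_i)\dot c_i|$ is an equality along the edge, so the edge is minimal. Hence $W$ is admissible.

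## 2 Notation and Preliminaries

We write $(\nabla B)_{kl}=\partial_lB_k$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $|Z|_A^2=Z\cdot AZ$. Let $v_{ij}=(q_j-q_i)/\sigma_{ij}$. On the interface between phases $i$ and $j$ of a partition, with normal $n$, we have $Dq=v_{ij}\otimes n\,|Dq|$. If $h\in C^1(\overline\Omega)^{P-1}$ vanishes on $\partial\Omega$, then
$$\int n\cdot\nabla^\perp(h\cdot v_{ij})\,d|Dq|=0,\tag{2.1}$$
where $(i,j)$ always denotes the pair of phases at the point of integration.

Uniformly bounded data give uniformly bounded solutions, see [23, Section 7.1.2]. Parabolic regularity then yields $\varepsilon|\nabla u_\varepsilon|\le C$ for $t\ge\varepsilon^2$. Let $e_\varepsilon$ be the energy density and
$$\Pi_\varepsilon=e_\varepsilon I-\varepsilon\nabla u_\varepsilon^\top\nabla u_\varepsilon,\qquad F_\varepsilon=-\varepsilon\nabla u_\varepsilon^\top\partial_tu_\varepsilon .$$
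Then $\operatorname{tr}\Pi_\varepsilon=2W(u_\varepsilon)/\varepsilon$, and
$$\partial_te_\varepsilon+\operatorname{div}F_\varepsilon=-\varepsilon|\partial_tu_\varepsilon|^2,\qquad\operatorname{div}\Pi_\varepsilon=F_\varepsilon .\tag{2.2}$$
On $\partial\Omega$ we have $F_\varepsilon\cdot N=0$ and $\Pi_\varepsilon N=e_\varepsilon N$. For Lipschitz $\varphi>0$, Young's inequality gives
$$\frac d{dt}\int\varphi e_\varepsilon+\frac12\int\varphi\varepsilon|\partial_tu_\varepsilon|^2\le\int\Big(\partial_t\varphi+\frac{|\nabla\varphi|^2}\varphi\Big)e_\varepsilon .\tag{2.3}$$

Up to three pairwise transversal curves through a point become straight lines in suitable *straightening coordinates* $w$, which depend smoothly on the curves. Indeed, map two of them to the axes. The third is then a graph $w_2=g(w_1)$, and one replaces $w_1$ by $g(w_1)$. We apply this to the smoothly extended arcs at a junction, and to an arc together with $\partial\Omega$.

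## 3 The Limit Measures

The structure of $\Pi$ in the next proposition is due to Bethuel [4] in the elliptic case and to [8] on the torus. We include a short proof of what we need, up to the boundary, following their strategy.

**Proposition 3.1.** *Let $u_\varepsilon$ be uniformly bounded solutions with bounded initial energy. Along a subsequence, $u_\varepsilon\to a(q)$ in $C([0,T];L^1)$, and $e_\varepsilon(t)\,dx\rightharpoonup\mu_t\ge|Dq(t)|$ on $\overline\Omega$ for every $t$. With $\mu=\mu_t\,dt$, moreover,*
$$\Pi_\varepsilon\rightharpoonup\Pi\mu,\qquad F_\varepsilon\rightharpoonup F\mu,\qquad\varepsilon|\partial_tu_\varepsilon|^2\rightharpoonup\omega .$$
*Put $A=I-\Pi$, $\zeta=\operatorname{tr}\Pi$ and $\vartheta=d|Dq(t)|/d\mu_t$. Then the following holds.*

1. *We have $\partial_t\mu+\operatorname{div}(F\mu)=-\omega$ for test functions on $\overline\Omega\times(0,T)$, and $\operatorname{div}(\Pi\mu)=F\mu$ for test fields tangent to $\partial\Omega$. For bounded Borel $\psi$ and $Z$,*
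$$\psi^2\omega\ge(2\psi F\cdot Z-|Z|_A^2)\mu .\tag{3.1}$$
2. *We have $\partial_tq=-Dq\,F$. Where $\vartheta>0$, we have $\Pi=\zeta(I-n\otimes n)$ and $\vartheta^2\le\zeta$.*
3. *We have $\Pi\ge0$ and $\zeta\le1$ almost everywhere with respect to $\mu$.*

*Proof.* For every directional derivative $\partial$ in space-time,
$$|\partial\, d_W(a_i,u_\varepsilon)|\le\sqrt{2W(u_\varepsilon)}\,|\partial u_\varepsilon| .\tag{3.2}$$
Hence $d_W(a_i,u_\varepsilon)$ is bounded in $L^\infty(0,T;BV)\cap C^{1/2}([0,T];L^1)$. This gives the convergence of $u_\varepsilon$ and the lower bound for $\mu_t$ in the usual way [2], [18]. By (2.2), the functions $t\mapsto\int\varphi e_\varepsilon$ are bounded in $BV$ for $\varphi\in C^1(\overline\Omega)$, so Helly's theorem yields $\mu_t$. The Cauchy–Schwarz inequality gives densities $\Pi\in L^\infty(\mu)$ and $F\in L^2(\mu)$.

*Ad 1.* Pass to the limit in (2.2) and in $\varepsilon|\psi\partial_tu_\varepsilon+(Z\cdot\nabla)u_\varepsilon|^2\ge0$, first for continuous $\psi$ and $Z$.

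*Ad 2.* By (3.2) we have $q\in BV(\Omega\times(0,T))$, its derivative is absolutely continuous with respect to $\mu$, and
$$\vartheta^2(n\cdot Z)^2\le\zeta|Z|_A^2\quad\text{for all }Z.$$
Let $\mathcal J$ be the space-time jump set of $q$, with normal $(\nu_x,\nu_t)$. Suppose that a vector measure in space-time has a measure as its divergence. Then its density with respect to $\mathcal H^2|_{\mathcal J}$ is tangent to $\mathcal J$ almost everywhere. Indeed, its blow-up at almost every point of $\mathcal J$ is divergence free and equals a constant vector times the area measure of the tangent plane.

Apply this to $(F\mu,\mu)$ and to the rows of $(\Pi\mu,0)$. Since $\mu$ has positive density on $\mathcal J$, we get $\nu_t=-F\cdot\nu_x$ and $\Pi\nu_x=0$. Thus $\nu_x\ne0$, $\partial_tq=-Dq\,F$ and $\Pi n=0$. The choice $Z=n$ gives $\vartheta^2\le\zeta$.

*Ad 3.* Clearly $\Pi\le I$ and $\zeta\ge0$, so it suffices to prove $\det\Pi=0$. On $\partial\Omega$, test the stress equation with $\delta g(\operatorname{dist}(x,\partial\Omega)/\delta)Z(x,t)$, where $g\in C_c^\infty(\mathbb R)$, $g(0)=0$ and $g'(0)=1$. Letting $\delta\to0$ gives $\Pi N=0$ there.

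In $\Omega$ we use a theorem of De Philippis, Rindler [9]: if a square-matrix-valued measure has a measure as its divergence, then its density is a singular matrix almost everywhere on its Lebesgue-singular part. So it remains to show that $\mu_t$ is singular for almost every $t$.

By Fatou's lemma we may fix $t>0$ and a further subsequence along which $\int\varepsilon|\partial_tu_\varepsilon|^2$ is bounded. Let $Q\Subset\Omega$ be a square of side $r$. Take a cutoff $\varphi$ in $Q$ with $\varphi=1$ on $\frac12Q$ and $|\nabla\varphi|\le C/r$. For a small fixed $\delta_0$ and $\delta\le\delta_0$ put
$$K_\delta=\{x\in Q:\min_i|u_\varepsilon-a_i|\ge\delta\},\qquad I_\varepsilon=\int_{K_{\delta_0}}\varphi\,W(u_\varepsilon)/\varepsilon .$$
Let $P_\delta(u)=\min\{1,\delta/|u-a_i|\}(u-a_i)$ for $|u-a_i|\le\delta_0$, cut off between the radii $\delta_0$ and $2\delta_0$. Then $P_\delta\cdot\nabla W\ge0$. Moreover, $DP_\delta\ge0$ within distance $\delta_0$ of the wells and $|DP_\delta|\le C\delta$ elsewhere. Test the equation with $\varepsilon\varphi P_\delta(u_\varepsilon)$, and use that $e_\varepsilon\le C/\varepsilon\le CW/\varepsilon$ on $K_{\delta_0}$. This gives
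$$\int_{Q\setminus K_\delta}\varphi e_\varepsilon\le C\delta I_\varepsilon+o(1),\qquad\int\varphi e_\varepsilon\le CI_\varepsilon+o(1).$$

Put $m_\varepsilon=\int_Qe_\varepsilon$. By the gradient bound, every horizontal or vertical section of $Q$ that meets $K_\delta$ carries energy at least $c_\delta$. So both coordinate projections of $K_\delta$ have measure at most $C_\delta m_\varepsilon$. Let $X=(X_1(x_1),X_2(x_2))$ consist of primitives of their indicator functions, with $|X|\le C_\delta m_\varepsilon$. On $K_\delta$ we have $\Pi_\varepsilon:\nabla X=2W/\varepsilon$. Testing (2.2) with $\varphi X$ therefore gives
$$2I_\varepsilon\le2\int_{Q\setminus K_\delta}\varphi e_\varepsilon+C_{\delta,t}\,m_\varepsilon\big(m_\varepsilon/r+m_\varepsilon^{1/2}\big).$$
For a small fixed $\delta$ we conclude that
$$\mu_t(\tfrac12Q)\le C_t\,\mu_t(\overline Q)\big(\mu_t(\overline Q)/r+\mu_t(\overline Q)^{1/2}\big).$$
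At Lebesgue-almost every centre we have $\mu_t(\overline Q)=O(r^2)$, and hence $\mu_t(\frac12Q)=O(r^3)$. So $\mu_t$ is singular. ∎

## 4 Calibrations

In Sections 4 and 5 we fix a classical flow $\bar q$.

### 4.1 States and Adapted Fields

A *state* at $(x,t)$ is one of the following:

- $\vartheta=0$ and a symmetric matrix $\Pi\ge0$ with $\zeta=\operatorname{tr}\Pi\le1$. In this case $n$ and $\xi$ below are read as $0$.
- A pair $i\ne j$, a unit vector $n$, and numbers $\vartheta>0$ and $\zeta$ with $\vartheta^2\le\zeta\le1$. In this case $\Pi=\zeta(I-n\otimes n)$.

By Proposition 3.1, $\mu$-almost every point carries a state. A state is *exact* if $\vartheta=\zeta=1$, $x\in\Gamma_{ij}(t)$ and $n=\bar n_{ij}$. At a length scale $\ell$, we measure the deviation from exactness by $\mathcal D_\ell=1$ if $\vartheta=0$, and otherwise by
$$\mathcal D_\ell=1-\vartheta+\min\Big\{1,\inf_{x'\in\Gamma_{ij}(t)}\big(\ell^{-2}|x-x'|^2+|n-\bar n_{ij}(x')|^2\big)\Big\}.$$
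Note that $1-\zeta\le2\mathcal D_\ell$.

Let $M$ be a field of $2\times(P-1)$ matrices and $B$ a vector field. We call $(M,B)$ *tangential* if $N^\top M=0$ and $N\cdot B=0$ on $\partial\Omega$. With $\xi=Mv_{ij}$, $D_t=\partial_t+B\cdot\nabla$ and $A=I-\Pi$, define the following functions of the state:
$$
\begin{aligned}
\rho&=1-\vartheta\,\xi\cdot n,&\beta&=2-\zeta-2\vartheta\,\xi\cdot n+\vartheta^2|\xi|^2,\\
b&=B+\vartheta(\operatorname{div}\xi)n,&S&=-A:\nabla B+\vartheta\,n\cdot\big((\xi\cdot\nabla)B-D_t\xi\big).
\end{aligned}
$$
For a function $f$ put $\nabla^\xi f=\nabla f-\vartheta(\xi\cdot\nabla f)n$. We have $An=n$ when $\vartheta>0$, and $\operatorname{tr}A=2-\zeta$. Hence the Cauchy–Schwarz inequality gives
$$|Z-\vartheta(\xi\cdot Z)n|_A^2\le\beta|Z|^2,\qquad\text{and}\qquad\beta\le2\rho\ \text{ if }|\xi|\le1.\tag{4.1}$$

A smooth tangential pair is *adapted* if
$$\xi=\bar n_{ij},\qquad\nabla|\xi|^2=0,\qquad B\cdot\bar n_{ij}=V\qquad\text{on each }\Gamma_{ij}.\tag{4.2}$$
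Given the first condition, the second reads $\bar n_{ij}\cdot\partial_k\xi=0$. So adapted pairs can be glued with a partition of unity.

**Lemma 4.1.** *Let $(M,B)$ be adapted, let $f$ be smooth, and let $\vartheta=\zeta=1$. Then $\rho$, $\beta$, $S$ and $|b-\nabla^\xi f|_A^2$ vanish at the exact states, together with their first derivatives in $(x,n)\in\mathbb R^2\times S^1$.*

*Proof.* Put $k=n-\xi$. The claim is clear for $\beta=|k|^2$ and for $\rho=\frac12|k|^2+\frac12(1-|\xi|^2)$. Since $A=n\otimes n$, the last function is the square of $n\cdot(b-\nabla^\xi f)$. At exact states this equals $V-H=0$. Next,
$$S=-k\cdot\big(D_t\xi+(\nabla B)^\top\xi\big)-\tfrac12D_t|\xi|^2+O(|k|^2).$$
The flow of $B$ transports the interface, so on it $D_t\xi+(\nabla B)^\top\xi$ is a multiple of $\xi$. Moreover, $k\cdot\xi=\frac12(1-|\xi|^2-|k|^2)$ is of second order. Finally, $1-|\xi|^2$ vanishes to second order on the space-time interface, and $D_t$ is tangent to it. So the same holds for $D_t|\xi|^2$. ∎

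At a triple junction we label the arcs cyclically by $l=1,2,3$, so that $\sum\sigma_lv_l=0$ and $\sum\sigma_l\bar n_l=0$. These relations determine the mutual angles. Hence $v_l\mapsto\bar n_l$ is an isometry on the span of the $v_l$. By affine independence, no other pair of phases has $v_{ij}$ in this span. Let $d_l$ be linear functions of the straightening coordinates that vanish on the arcs. We normalize them by $\sum\sigma_ld_l=0$ and $\nabla d_l\cdot\bar n_l>0$.

**Lemma 4.2.** *Let smooth fields $\tilde\xi_l$ satisfy the first two conditions in (4.2) on the $l$-th arc. On a domain that is star-shaped in $w$, there are smooth fields $Z_l$, tangent to $\{d_l=0\}$, with*
$$\sum_l\sigma_l(\tilde\xi_l-d_lZ_l)=0 .$$
*They depend linearly and continuously on $Z=\sum\sigma_l\tilde\xi_l$. The fields $\tilde\xi_l-d_lZ_l$ satisfy the same two conditions.*

*Proof.* At the junction $p(t)$ we have $Z=0$ and $\operatorname{div}Z=-\sum\sigma_lH_l=-\dot p\cdot\sum\sigma_l\bar n_l=0$. So the linear part of the vector field $Z$ in the coordinates $w$ is trace free. Let $\tau_l$ span the line $\{d_l=0\}$. The three maps $w\mapsto d_l(w)\tau_l$ form a basis of the trace-free matrices, and the $d_l^2$ form a basis of the quadratic forms. Taylor's formula with integral remainder therefore gives
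$$Z=\sum_l\sigma_ld_l(\alpha_l\tau_l+d_lZ_l')$$
with numbers $\alpha_l(t)$ and smooth fields $Z_l'$. Take $Z_l=\alpha_l\tau_l+d_lZ_l'$. The last claim follows from $Z_l\cdot\bar n_l=0$ on the arc. ∎

### 4.2 Existence of Calibrations

From now on $\ell(x,t)=\sqrt t+\operatorname{dist}(x,\mathcal V)$, with $\ell=1$ if $\mathcal V=\emptyset$.

**Proposition 4.3.** *There is a tangential $C^1$ pair $(M,B)$ on $\overline\Omega\times(0,T]$ such that, for all states,*
$$|\xi|\le1,\qquad\ell|\nabla M|+\ell|B|+\ell^2|\nabla B|\le C,$$
$$c\,\mathcal D_\ell\le\rho\le C\,\mathcal D_\ell,\qquad|S|+|b|_A^2\le C\ell^{-2}\rho .\tag{4.3}$$

*Proof.* By Definition 1.2, the parabolic rescalings of the flow by $\ell(x,t)$ around $(x,t)$ form a smoothly precompact family. So we can cover $\overline\Omega\times(0,T]$ with bounded overlap by cylinders of parabolic size comparable to $\ell$, with the following properties. Each contains no interface, one arc (possibly ending on $\partial\Omega$), or one triple junction. Each has straightening coordinates $w(x,t)$ with uniform bounds after rescaling. We rescale to $\ell\approx1$.

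If the cylinder contains no interface, let $M=0$ and $B=0$. Otherwise define $B$ by $D_tw=0$.

For one arc $\{d=0\}$, let $M=(1-d^2)\,\tilde\xi\otimes v_{ij}$. Here $\tilde\xi$ is a smooth unit field that extends $\bar n_{ij}$ and is tangent to $\partial\Omega$. It exists because its angle is prescribed on two transversal curves, consistently by the 90° condition.

At a junction apply Lemma 4.2 to $\tilde\xi_l=\nabla d_l/|\nabla d_l|$. With the Euler field $X=w\cdot\partial_w$ and a constant $K$, set
$$M^{\rm sm}v_l=\tilde\xi_l-d_l(Z_l+KX),$$
and let $M^{\rm sm}$ vanish on the orthogonal complement of the $v_l$. This gives an adapted pair. We have $\tilde\xi_l\cdot Z_l=O(d_l)$ and $\tilde\xi_l\cdot X=d_l/|\nabla d_l|$. So $|M^{\rm sm}v_l|^2\le1-d_l^2$, if $K$ is large and the cylinder is then chosen small. For the other pairs, $|M^{\rm sm}v_{ij}|\le1-c$.

Finally put $M=(1-g(w))M^{\rm sm}$. Here $g\ge0$ is homogeneous of degree two and smooth away from $0$. It vanishes in conical neighbourhoods of the three arcs and is positive on the three opposite half-lines.

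Glue the local pairs with a partition of unity. Each of them satisfies
$$|Mv_{ij}|\le1-c\min\{1,\operatorname{dist}(x,\Gamma_{ij})^2\},$$
hence so does the glued pair. Since $\xi$ is Lipschitz and equals $\bar n_{ij}$ on $\Gamma_{ij}$, this gives $\rho\ge c\mathcal D_\ell$.

Without the terms containing $g$, the glued pair is adapted. For it, Lemma 4.1 and Taylor's formula bound $|\rho|$, $|S|$ and $|b|_A^2$ by $C\mathcal D_\ell$. On the support of $g$ we have $|w|^2\le C\mathcal D_\ell$. The glued field $B$ equals $\dot p$ at the junction, so $D_tw=O(|w|)$. Therefore the terms containing $g$ change $M$ and $D_tM$ by $O(|w|^2)$, and $\nabla M$ by $O(|w|)$. This preserves the three bounds. ∎

## 5 The Model Problem at a Vertex

We fix a vertex and place it at the origin. Let
$$y=x/\sqrt t,\qquad f=\frac{|x|^2}{4t}-\frac12\log t,$$
and for a pair $(M,B)$ define
$$\mathcal R=(D_tf+\operatorname{div}B)\rho+S+\tfrac12|b-\nabla^\xi f|_A^2 .$$
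In this section $R$ is large, and constants do not depend on $R$ unless indicated.

### 5.1 A Calibration for the Expander

**Lemma 5.1.** *There are $\eta\in(0,\frac14]$ and a self-similar pair $\big(M^0(y),t^{-1/2}B^0(y)\big)$ adapted to $\sqrt t\,\Sigma$ with the following properties, for all states at $t=1$. For a boundary vertex, $\Omega$ is replaced by the tangent half-plane.*

1. *We have $|\xi|\le1$ and $\mathcal R\le-\frac\eta2\rho$. Moreover, $B^0-y/2$ is bounded.*
2. *We have $\rho\le CR^2\mathcal D_1$ for $R-1\le|y|\le R+2$.*
3. *There is a bounded $h\in C^{1,1}_{\rm loc}(\mathbb R^2)^{P-1}$, equal to zero unless $\Sigma$ is a triod, such that*
$$\rho':=\rho-\vartheta e^{-f}\,n\cdot\nabla^\perp(h\cdot v_{ij})\ge c(R_0)\,\mathcal D_1\quad\text{for }|y|\le R_0\text{ and every }R_0 .$$
*Locally $|\nabla h|\le C\operatorname{dist}(y,\Sigma)^2$. On $\operatorname{supp}h\cap\{R-1\le|y|\le R+2\}$ we have $\operatorname{dist}(y,\Sigma)\ge c/R$.*

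*Proof.* The arcs of $\Sigma$ are geodesics of the complete metric $\mathsf g=e^{2f}|dy|^2$, whose Gauss curvature is $-e^{-2f}<0$. Let $p$ be the junction, the boundary point, or any point of $\Sigma$, according to the case. By the Cartan–Hadamard theorem, normal coordinates $w$ at $p$ are global. We normalize $Dw(p)=e^{f(p)}I$. In these coordinates $\Sigma$ consists of half-lines from $0$. The boundary of the half-plane is a geodesic, so it also becomes a line.

In polar coordinates, $\mathsf g=dr^2+J^2d\theta^2$ with $\partial_r^2J=e^{-2f}J$. Thus $J$ is convex in $r$, and
$$r\,\partial_rJ\ge J,\qquad1-r^2/J^2\ge c\min\{r^2,1\}.$$
Let $e_r,e_\theta$ be the Euclidean unit vectors along the coordinate lines in the $y$-plane. Let $\hat e_r,\hat e_\theta$ be the polar frame in the $w$-plane, and put $X=r\partial_r=re^{-f}e_r$. The distance $r$ differs from $\int_0^{|y|}e^{s^2/4}ds$ by a bounded amount. Hence $r\approx e^f/|y|$ for large $|y|$, and
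$$|X|\le C\min\{r,1\},\qquad|X|\,|\nabla f|\le C .$$

Let $M_p$ map $v_{ij}$ to $\bar n_{ij}(p)$ for the pairs present in $\Sigma$, and vanish on the orthogonal complement. Then $\nu=M_pv_{ij}$ has length one for these pairs and length less than one for all others. Define
$$M^0=e^{-f}\operatorname{adj}(Dw)\,M_p,\qquad B^0=y/2-\eta X .$$
Then
$$\xi=\frac rJ(\nu\cdot\hat e_r)e_r+(\nu\cdot\hat e_\theta)e_\theta,\qquad|\xi|^2=|\nu|^2-\Big(1-\frac{r^2}{J^2}\Big)(\nu\cdot\hat e_r)^2.\tag{5.1}$$
So the pair is adapted, $|\xi|\le1$, and $(\xi\cdot X)^2\le C(1-|\xi|^2)$.

*Ad 1.* The field $e^f\xi$ represents the pull-back by $w$ of a constant one-form. This form is closed and equals its Lie derivative along the Euler field $X$. In other words,
$$\operatorname{div}\xi+\xi\cdot\nabla f=0,\qquad(\operatorname{div}X+X\cdot\nabla f)\xi+(X\cdot\nabla)\xi-(\xi\cdot\nabla)X=\xi .$$
The first identity gives $b-\nabla^\xi f=-\eta X$. By (4.1),
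$$|X|_A^2\le4|X|^2\rho+2(\xi\cdot X)^2\le C\rho .$$

The expression $(D_tf+\operatorname{div}B)\rho+S$ is affine in $B$. For $B=y/2$ we have $D_tf=-\frac12$ and $D_t\xi=0$, so it equals $-\frac12(1-\zeta)$. By the second identity, the part $-\eta X$ contributes
$$-\eta\big(X\cdot\nabla f+\Pi:\nabla X-\vartheta\,\xi\cdot n\big).$$
Since $r\partial_rJ\ge J$, we have $\mathcal L_X\mathsf g\ge2\mathsf g$, that is, $\operatorname{sym}\nabla X\ge(1-X\cdot\nabla f)I$. As $\Pi\ge0$, the bracket is at least $\rho-(1-\zeta)(1-X\cdot\nabla f)$. Altogether,
$$\mathcal R\le-(\tfrac12-C\eta)(1-\zeta)-\eta\rho+C\eta^2\rho .$$
It remains to take $\eta$ small.

*Ad 2.* We claim that $|\nabla\theta|+|\nabla e_r|\le CR$ for $R-2\le|y|\le R+3$. First, $|\nabla\theta|=e^f/J\le e^f/r\le CR$. The geodesic equation gives $|(e_r\cdot\nabla)e_r|\le|\nabla f|$.

Let $s$ be Euclidean arc length along the geodesic from $p$, and put $U=\partial_s\log J>0$. Then
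$$(e_\theta\cdot\nabla)e_r=(U-\partial_sf)e_\theta,\qquad\partial_sU=1+U\partial_sf-U^2 .$$
Discs centred at $0$ are geodesic balls, hence convex. So $|\partial_sf|\le CR$ along the geodesic. The Riccati equation then gives $U\le CR$ for $s\ge1$, which proves the claim.

Now let $y'\in\Sigma_{ij}$ and $|y-y'|\le1$. By (5.1) and the claim, both $|\xi(y)-\bar n_{ij}(y')|^2$ and $1-|\xi(y)|^2$ are at most $CR^2|y-y'|^2$. This proves 2.

*Ad 3.* On bounded sets, (5.1) gives $1-|\xi|^2\ge c(\nu\cdot w)^2$ for the pairs present, and $1-|\xi|^2\ge c$ for the others. This proves the estimate with $h=0$, except near the half-lines opposite to the arcs of a triod.

For these, let $k_l(\theta)$ be a cutoff that equals one near the direction opposite to the $l$-th arc and has small support. Put
$$h=\delta\sum_l\pm h_0(r)k_l(\theta)v_l,\qquad h_0(r)=\frac{r^3}{1+r^3}.$$
Passing from $\rho$ to $\rho'$ replaces $\xi$ by $\xi'=\xi+e^{-f}\nabla^\perp(h\cdot v_{ij})$, and $|\xi'-\xi|\le C\delta\min\{r^2,1\}$.

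On $\operatorname{supp}k_l$ we have $1-|\xi|\ge c\min\{r^2,1\}$, unless the pair is $l$ and $\theta$ lies in the interval where $k_l=1$. So outside this case the change is absorbed for small $\delta$. In the remaining case $\xi'-\xi=\pm\delta h_0'e_\theta$. We choose the sign opposite to that of $\nu\cdot\hat e_\theta$, and get $|\xi'|^2\le1-c\delta h_0'$.

Therefore $|\xi'|\le1-c\min\{1,\operatorname{dist}(y,\Sigma_{ij})^2\}$ on bounded sets, which gives the estimate for $\rho'$. The last two assertions follow from the definition of $h$ and $|\nabla\theta|\le CR$. ∎

### 5.2 Transfer to the Classical Flow

From now on, $\rho$ without a superscript refers to the pair of Proposition 4.3. For $|y|\le R+1$, (4.3) gives
$$c\rho\le\mathcal D_{\sqrt t}\le CR^2\rho .\tag{5.2}$$

**Lemma 5.2.** *Fix $R_0$ and $R>R_0$. For small $t$ there are an adapted pair $(M^*,B^*)$ on $\{|y|\le R+2\}$ and functions $h^*(y,t)$ with the following properties. We have $\sqrt tB^*\to B^0$ uniformly as $t\to0$. For $|y|\le R+1$, with $o(1)$ referring to $t\to0$ at fixed $R$:*

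1. *$t\mathcal R^*+\frac\eta2\rho^*\le o(1)\rho$ and $|\rho^*|\le C(R)\rho$.*
2. *If $|y|\ge R$, then $|\rho^*|+\beta^*+|h^*|\le CR^4\rho$.*
3. *$\rho^*-\vartheta e^{-|y|^2/4}\,n\cdot\nabla_y^\perp(h^*\cdot v_{ij})\ge\big(c(R_0)\mathbf 1_{\{|y|\le R_0\}}-o(1)\big)\rho$.*

*Here $h^*=0$ unless $\Sigma$ is a triod.*

*Proof.* By Definition 1.2 there are diffeomorphisms $\Psi_t$ on $\{|y|\le R+4\}$ that map $\Sigma$ to $t^{-1/2}\Gamma(t)$. For a boundary vertex they also map the half-plane to $t^{-1/2}\Omega$. They tend to the identity with all derivatives in $(y,\log t)$. One obtains them from straightening coordinates near $p$ and from normal graphs elsewhere.

Define $B^*$ by pushing forward $\partial_t+t^{-1/2}B^0\cdot\nabla$ with $(x,t)\mapsto(\sqrt t\,\Psi_t(y),t)$. For each arc, rotate $(M^0v_l)\circ\Psi_t^{-1}$ by a small smooth angle, so that it equals $\bar n_l$ on the arc and is tangent to $\partial\Omega$. For a triod, correct these fields by Lemma 4.2 in the coordinates $w\circ\Psi_t^{-1}$. The correction tends to zero because $\sum\sigma_lM^0v_l=0$. Let $M^*$ take these values on the $v_l$ and vanish on their orthogonal complement. Then $(M^*,\sqrt tB^*)\to(M^0,B^0)$ smoothly. Put $h^*=h\circ\Psi_t^{-1}$.

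Let $\Psi_t$ act on states by $(y,n)\mapsto\big(\Psi_t(y),D\Psi_t^{-\top}n/|D\Psi_t^{-\top}n|\big)$, keeping $\vartheta$ and $\zeta$ fixed, and keeping $\Pi$ fixed if $\vartheta=0$. This action preserves exact states and changes $\mathcal D$ by at most a factor two.

Let $G^*$ be one of $\rho^*$, $\beta^*$, $t\mathcal R^*$, and let $G^0$ be its analogue for the expander. For each pair $(i,j)$, the difference $G^*\circ\Psi_t-G^0$ tends to zero in $C^2$ as a function of $(y,n,\vartheta,\zeta)$. By Lemma 4.1 it vanishes at the exact states, together with its first derivatives in $(y,n)$. Taylor's formula gives
$$|G^*\circ\Psi_t-G^0|\le o(1)\,\mathcal D_1 .$$
For $\vartheta=0$ this follows from uniform convergence. The terms containing $\nabla h^*$ and $\nabla h$ differ by $o(1)|\nabla h|\le o(1)\mathcal D_1$. All assertions now follow from Lemma 5.1, (4.1) and (5.2). ∎

## 6 The Initial Layer

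In this section $W$ is admissible and $u_0$ is generic. The aim is the following result.

**Proposition 6.1.** *There is $K_0$ such that, for $t_\varepsilon=K_0\varepsilon^2|\log\varepsilon|$,*
$$u_\varepsilon(t_\varepsilon)\to a(\bar q_0)\ \text{ in }L^1,\qquad\limsup_{\varepsilon\to0}E_\varepsilon(u_\varepsilon(t_\varepsilon))\le\sigma\mathcal H^1(\Gamma_0).$$

As in the scalar case [7], [1], we compare with the reaction ODE, but only until the layer has width of order $\varepsilon$. After that we use the energy in an expanding window, in the spirit of [15].

Put $\Lambda=|\log\varepsilon|$, $\Omega_\varepsilon=\Omega/\varepsilon$, $\Gamma_\varepsilon=\Gamma_0/\varepsilon$ and $U(z,s)=u_\varepsilon(\varepsilon z,\varepsilon^2s)$. Then
$$\partial_sU=\Delta U-\nabla W(U),$$
and $U$ and $e=\frac12|\nabla U|^2+W(U)$ are uniformly bounded. Balls are understood to be intersected with $\overline{\Omega_\varepsilon}$. For each centre $z_0$ there is a smooth function $\varrho$ with
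$$\big|\varrho-|z-z_0|\big|+|\nabla\varrho|+|\Delta\varrho|\le C,\qquad\partial_N\varrho>0 .$$
To obtain it, add a multiple of a truncated boundary distance to $(1+|z-z_0|^2)^{1/2}$.

### 6.1 Comparison with the Reaction Equation

**Lemma 6.2.** *There are $\delta_1,c_1,V_1>0$ with the following property. If $|U(\cdot,s_1)-a_i|\le\delta\le\delta_1$ on $B_d(z_0)$, then for $s\ge1$,*
$$(|U-a_i|+|\nabla U|)(z_0,s_1+s)\le C\delta e^{-c_1s}+Ce^{V_1s-d}.$$

*Proof.* Let $\tilde U$ be the solution that starts from the projection of $U(\cdot,s_1)$ onto $\overline{B_\delta(a_i)}$. Convexity of $W$ near $a_i$ and the scalar maximum principle give $|\tilde U-a_i|\le\delta e^{-c_1s}$. The function $|U-\tilde U|$ is a subsolution of $\partial_s-\Delta-C$ and vanishes initially on $B_d(z_0)$. Hence it is at most $Ce^{V_1s+\varrho-d}$ for large $V_1$. Local parabolic estimates bound the gradient. ∎

Let $\Phi_s$ be the flow of $-\nabla W$, restricted to a large invariant disc. Let $\lambda(u)$ be the largest eigenvalue of $-D^2W(u)$. Denote by $\lambda_0$ and $\lambda_1$ its values at $0$ and at the saddles. By symmetry, $D^2W(0)=-\lambda_0I$, and the $Y_k$ are the stable manifolds of the saddles.

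Fix a small $r_*>0$. For $r>0$ put $s_r=\lambda_0^{-1}\log_+(r_*/r)$. Let $\bar\lambda(s)=\lambda_0$ for $s<s_r$ and $\bar\lambda(s)=\lambda_1$ afterwards, and set $G_r(s)=\exp\int_0^s\bar\lambda$.

**Lemma 6.3.** *For $r/2\le|u|\le2r$, the following holds uniformly in $r$.*

1. *$\lambda(\Phi_su)\le\bar\lambda(s)+C|\nabla W(\Phi_su)|$.*
2. *$|D\Phi_s(u)|\le CG_r(s)$ and $|D^2\Phi_s(u)|\le CG_r(s)^2$.*
3. *For every small $\delta$ there is $L$ with the following property. If $G_r(s)\operatorname{dist}(u,Y)\ge L$, then $\Phi_su$ is within $\delta$ of the well in the same component of $\mathbb R^2\setminus Y$ as $u$.*

*Proof. Ad 1.* Near $0$ we have $\frac d{ds}\log|\Phi_su|=\lambda_0+O(|\Phi_su|)$. Hence $|\Phi_su|\le4r_*$ for $s<s_r$, and $|\Phi_su|\ge r_*/4$ for $s\ge s_r$. The claim follows because the distance to the critical set is at most $C|\nabla W|$.

*Ad 2.* Nondegeneracy gives $|\nabla W|^2\ge c\min_k|W-W_k|$, where the $W_k$ are the critical values. Therefore
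$$\int_0^\infty|\nabla W(\Phi_su)|\,ds\le C.\tag{6.1}$$
With 1., this gives $\exp\int_{s'}^s\lambda(\Phi u)\le CG_r(s)/G_r(s')$. Now apply Duhamel's formula to the first two variational equations.

*Ad 3.* By symmetry, let $u$ lie in the invariant sector spanned by $a_1,a_2$. Let $u^2$ be the coordinate orthogonal to $Y_3$, positive at $a_2$. Then $|u^2|\ge\operatorname{dist}(u,Y)$. Along the flow, $\dot u^2=g(u)u^2$ with a smooth function $g$, which equals $\lambda_0$ at $0$ and $\lambda_1$ at the saddle.

Until the trajectory enters one of the invariant $\delta$-discs around the wells, we have $g\ge\bar\lambda-C_\delta|\nabla W|$. By (6.1), up to that time $|(\Phi_su)^2|\ge c_\delta|u^2|G_r(s)$. The left side is bounded, and the sign of $u^2$ is preserved. This proves the claim. ∎

Put $\bar U(z,s)=\Phi_s(u_0(\varepsilon z))$. It satisfies the Neumann condition.

**Lemma 6.4.** *Let $\delta_0$ be small and fixed. Let $r=|u_0(\varepsilon z_0)|\ge\varepsilon^{2/3}$, and define $s_*$ by $\varepsilon G_r(s_*)=\delta_0$. Then $s_*\le C\Lambda$, and $s_*-s_r\to\infty$ uniformly. For small $\varepsilon$,*
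$$|U-\bar U|\le C\varepsilon^2G_r^2\quad\text{on }B_{\Lambda^4}(z_0)\times[0,s_*],\tag{6.2}$$
*with $C$ independent of $\delta_0$. Moreover, there is $L_1$ such that*
$$|U(z,s_*)-a(\bar q_0(\varepsilon z))|\le\delta_1\quad\text{for }z\in B_{\Lambda^4}(z_0),\ \operatorname{dist}(z,\Gamma_\varepsilon)\ge L_1.\tag{6.3}$$

*Proof.* The claims on $s_*$ follow from the definition of $G=G_r$. On $B_{2\Lambda^4}(z_0)$, Lemma 6.3 gives
$$|\nabla\bar U|\le C\varepsilon G,\qquad|D^2\bar U|\le C\varepsilon^2G^2,\qquad\lambda(\bar U)\le\tfrac54\bar\lambda+K_1|\nabla W(\bar U)|^2$$
with a constant $K_1$. Where $v=|U-\bar U|$ is positive, it satisfies
$$(\partial_s-\Delta-\lambda(\bar U))v\le Cv^2+C\varepsilon^2G^2 .$$
Consider
$$h_1=C_0\varepsilon^2G^2e^{-K_1W(\bar U)},\qquad h_2=C_0e^{V_2s+\varrho-2\Lambda^4}.$$
We have $\partial_sh_1=(2\bar\lambda+K_1|\nabla W(\bar U)|^2)h_1$ and $|\Delta h_1|\le C\delta_0^2h_1$. Hence $(\partial_s-\Delta-\lambda(\bar U))h_1\ge\frac12\bar\lambda h_1$.

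At a first point where $v=h_1+h_2$, boundedness of $v$ gives $v^2\le2h_1^2+Ch_2$. Such a point cannot exist if $C_0$ and $V_2$ are large and $\delta_0$ is then small. The boundary is excluded as well, because $\partial_Nh_2>0$ and $h_2>v$ on $\{|z-z_0|=2\Lambda^4\}$. On $B_{\Lambda^4}(z_0)$ we have $h_2\le\varepsilon^2$, so (6.2) follows.

Genericity gives $\operatorname{dist}(u_0(x),Y)\ge c\operatorname{dist}(x,\Gamma_0)$. If $C\delta_0^2\le\delta_1/2$, then (6.3) follows from (6.2) and Lemma 6.3, 3. ∎

### 6.2 The Generated Profile

The *special points* are the junctions and the boundary points of $\Gamma_\varepsilon$. A *base point* is a point $z_0\in\Gamma_\varepsilon$ at distance at least $\varepsilon^{-2/5}$ from them. Lemma 6.4 applies at base points.

Use Cartesian coordinates centred at $z_0$, with $z_1$ tangential. In $B_{\Lambda^4}(z_0)$, the set $\Gamma_\varepsilon$ is one arc within $O(\varepsilon\Lambda^8)$ of $\{z_2=0\}$. By symmetry, let the adjacent wells be $a_-=a_1$ and $a_+=a_2$. For given $\delta$ and $L$, define the window and its weight by
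$$l(s)=L+|\log\delta|+(V_1+c_1)s,\qquad\chi(z_2,s)=\exp\big(-(|z_2|-l(s))_+\big).$$

**Lemma 6.5.** *For every $\delta\in(0,\delta_1]$ there are $L$ and $s_\delta$ with the following property. For small $\varepsilon$, every base point, and $s_1=s_*+s_\delta$,*
$$|U(z,s_1)-a_\pm|\le\delta\quad\text{if }|z|\le\Lambda^4/2,\ \pm z_2\ge L,\tag{6.4}$$
$$\int_{|z_2|\le\Lambda^3}\chi(z_2,1)\,e(z,s_1+1)\,dz_2\le\sigma+\delta\quad\text{if }|z_1|\le\Lambda^3.\tag{6.5}$$

*Proof. Step 1: the limit is one-dimensional.* Take any sequence of base points. Translate by $s_*$ in time and by any $(z_1^\varepsilon,0)$ with $|z_1^\varepsilon|\le\Lambda^4/2$ in space. Along a subsequence, $U$ and $\bar U$ converge locally on $\mathbb R^2\times\mathbb R$ to limits $U_\infty$ and $\bar U_\infty$. For $s\le0$,
$$|\nabla\bar U_\infty|\le C\delta_0e^{\lambda_1s},\qquad|D^2\bar U_\infty|+|U_\infty-\bar U_\infty|\le C\delta_0^2e^{2\lambda_1s}.$$
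Since $s_*-s_r\to\infty$, the function $\bar U_\infty$ equals the saddle on $\{z_2=0\}$. So every trajectory $\bar U_\infty(z,\cdot)$ lies on the unstable manifold.

Parametrize this manifold by $\gamma$, with $\Phi_s\gamma(x)=\gamma(e^{\lambda_1s}x)$ and $(\gamma^2)'(0)=1$. Then $\bar U_\infty=\gamma(e^{\lambda_1s}k(z))$, where $k=\lim_{s\to-\infty}e^{-\lambda_1s}\bar U_\infty^2$ and the superscript denotes the second component. The bound on second derivatives shows that $k$ is affine. Thus $k(z)=k_0z_2$. The gradient bound and Lemma 6.3, 3. give $1/C\le k_0\le C$.

Let $\Theta_n$ be the solution that equals $\bar U_\infty$ at time $-n$. The barrier $h_1$ shows $|\Theta_n-\bar U_\infty|\le C\delta_0^2e^{2\lambda_1s}$ on $[-n,0]$. Hence $|U_\infty-\Theta_n|$ is a subsolution of $\partial_s-\Delta-\lambda(\bar U_\infty)-C\delta_0^2$ there. The function $\exp\big(\frac32\lambda_1s-K_1W(\bar U_\infty)\big)$ is a supersolution. So $|U_\infty-\Theta_n|\le Ce^{-\lambda_1n/2}$ on $[-n,0]$, and $\Theta_n\to U_\infty$.

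A change of $k_0$ is a shift in time. Consequently every limit has the form $\Theta(z_2,s+s_0)$, with one fixed solution $\Theta$ and $|s_0|\le C$.

Convex invariant sets of the reaction term are invariant for the parabolic system [28]. So the $\Theta_n$, and hence $\Theta$, take values in $K$. The second component of $\Theta_n$ is odd in $z_2$ and solves a linear scalar equation. By the maximum principle it is nonnegative for $z_2\ge0$, and the same holds for $\Theta$.

*Step 2: long-time behaviour of $\Theta$.* Normalize the time so that $\Theta$ inherits (6.3) at $s=0$. Use the window with $\delta=\delta_1$ and $L=L_1+1$. Outside it, Lemma 6.2 gives $|\Theta-a_\pm|+|\partial_z\Theta|\le Ce^{-c_1s}$. The one-dimensional version of (2.3), with weight $\chi$, then gives
$$\sup_{s\ge1}\int\chi\,e(\Theta)\,dz+\int_1^\infty\!\!\int\chi|\partial_s\Theta|^2\,dz\,ds<\infty .$$
Hence every limit of $\Theta(\cdot+z_n,\cdot+s_n)$ with $s_n\to\infty$ is a stationary solution in $K$ with finite energy. By Definition 1.7, its energy is at most $\sigma$.

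If $z_n\to+\infty$, the second component of the limit is nonnegative. It then cannot connect $a_1$ and $a_2$, so it equals $a_+$. The case $z_n\to-\infty$ is symmetric. Thus $\Theta(z,s)\to a_\pm$ as $(z,s)\to(\pm\infty,\infty)$.

*Step 3: conclusion.* Choose $L$ such that $|\Theta-a_\pm|\le\delta/2$ for $\pm z\ge L$ and $s\ge L$. For this $L$ and $\delta$, Step 2 and dominated convergence give
$$\limsup_{s\to\infty}\int\chi(z,1)\,e(\Theta(z,s))\,dz\le\sigma .$$
Now take $s_\delta$ large. Step 1, which holds with local $C^1$ convergence in space, yields (6.5). It also yields (6.4) for $|z_2|$ in any bounded range. For $|z_2|$ larger than a constant depending on $s_\delta$, (6.4) follows from (6.3) and Lemma 6.2. ∎

### 6.3 Proof of Proposition 6.1

Choose $K_0$ such that $s_\varepsilon=K_0\Lambda$ satisfies $s_\varepsilon-s_*\ge3\Lambda/c_1$ for all points in Lemma 6.4. We split $\Omega_\varepsilon$ into three parts.

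The balls of radius $2\varepsilon^{-2/5}$ around the special points contribute $O(\varepsilon^{1/5})$ to $E_\varepsilon=\varepsilon\int e\,dz$.

At the remaining points with $\operatorname{dist}(z,\Gamma_\varepsilon)\ge\Lambda^2$, (6.3) and Lemma 6.2 give
$$|U-a(\bar q_0)|+|\nabla U|\le C\varepsilon^3\quad\text{at time }s_\varepsilon .$$
This proves the convergence in $L^1$. The energy of this part tends to zero.

For the third part, fix $\delta$ and a base point. By (6.4) and Lemma 6.2, for $s\ge s_1+1$,
$$e\le C\delta^2e^{-2c_1(s-s_1)}\quad\text{on }B_{\Lambda^3}(z_0)\cap\{|z_2|\ge l(s-s_1)\}.\tag{6.6}$$
Use the weight $\varphi=\chi(z_2,s-s_1)e^{-|z_1|/\Lambda}$ in (2.3). Its integral outside $B_{\Lambda^3}(z_0)$ is $O(\varepsilon)$ for $s\le s_\varepsilon$. Therefore
$$\frac d{ds}\int\varphi e\le\Lambda^{-2}\int\varphi e+C\delta^2\Lambda e^{-2c_1(s-s_1)}+C\varepsilon .$$
Integrate from $s_1+1$ to $s_\varepsilon$, using (6.5) at the initial time and (6.6) outside the final window. Uniformly in the base point, we obtain
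$$\frac1{2\Lambda}\int_{B_{\Lambda^3}(z_0)}e^{-|z_1|/\Lambda}\,e(z,s_\varepsilon)\,dz\le\sigma+C\delta+o(1).$$
Now integrate over all base points with respect to $\mathcal H^1$. The curvature of $\Gamma_\varepsilon$ is $O(\varepsilon)$. So every point of the third part receives total weight at least $1-o(1)$. This part therefore contributes at most $(\sigma+C\delta+o(1))\mathcal H^1(\Gamma_0)$ to $E_\varepsilon$. Since $\delta$ is arbitrary, the proof is complete. ∎

## 7 Difference Estimate and Proofs of the Convergence Theorems

### 7.1 The Weighted Relative Energy Inequality

Let $(q,\mu,\Pi,F,\omega)$ be a limit as in Proposition 3.1. All differential inequalities below hold in the sense of distributions in $t$.

**Lemma 7.1.** *For any tangential $C^1$ pair $(M,B)$ and any $\psi\in C^1(\overline\Omega\times(0,T))$, the associated quantities satisfy*
$$\frac d{dt}\int\psi^2\rho\,d\mu_t\le\int\Big[\big(D_t(\psi^2)+\psi^2\operatorname{div}B\big)\rho+\psi^2S+\tfrac14|\psi b-2\nabla^\xi\psi|_A^2\Big]d\mu_t .\tag{7.1}$$

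*Proof.* By approximation we may assume that the fields are smooth. Put $\varphi=\psi^2$. Since $N^\top M=0$, we have $\int\varphi\vartheta\,\xi\cdot n\,d\mu_t=-\int q\cdot\operatorname{div}(\varphi M)\,dx$. Proposition 3.1 therefore gives
$$\frac d{dt}\int\varphi\rho\,d\mu_t=\int\Big[\partial_t\varphi+F\cdot\nabla\varphi-\vartheta\,\partial_t(\varphi\xi)\cdot n-\vartheta(F\cdot n)\operatorname{div}(\varphi\xi)\Big]d\mu_t-\int\varphi\,d\omega .$$
We add two expressions that vanish:
$$\int\big[\varphi B\cdot F+\Pi:\nabla(\varphi B)\big]d\mu_t,$$
$$-\int\vartheta\,n\cdot\big[\varphi(\operatorname{div}B)\xi+(B\cdot\nabla)(\varphi\xi)-\operatorname{div}(\varphi\xi)B-\varphi(\xi\cdot\nabla)B\big]d\mu_t .$$
The first vanishes by the stress equation. The second vanishes by (2.1), because its bracket equals $\nabla^\perp\det(B,\varphi\xi)$ and the determinant is zero on $\partial\Omega$.

Put $Z=2\nabla^\xi\psi-\psi\vartheta(\operatorname{div}\xi)n$, so that $\psi Z=\nabla\varphi-\vartheta\operatorname{div}(\varphi\xi)n$. Using $\Pi=I-A$ and $An=n$, the total integrand with respect to $\mu_t$ becomes
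$$(D_t\varphi+\varphi\operatorname{div}B)\rho+\varphi S+\psi F\cdot(\psi B+Z)-\psi B\cdot AZ .$$
Apply (3.1) with the field $\frac12(\psi B+Z)$. The last two terms and the dissipation are together at most
$$\tfrac14|\psi B+Z|_A^2-\psi B\cdot AZ=\tfrac14|\psi B-Z|_A^2 .$$
Since $\psi B-Z=\psi b-2\nabla^\xi\psi$, this is (7.1). ∎

### 7.2 Difference Estimate

**Theorem 7.2.** *Under the assumptions of Theorem 1.4, every limit satisfies $\int\rho\,d\mu_t=0$ for almost every $t\in(0,T)$.*

*Proof. Step 1: a bound of critical order.* By (7.1) with $\psi=1$ and Proposition 4.3,
$$\frac d{dt}\int\rho\,d\mu_t\le C\int\ell^{-2}\rho\,d\mu_t .\tag{7.2}$$
Moreover,
$$\int\rho\,d\mu_t=\mu_t(\overline\Omega)-L(\bar q(t))+\int(q-\bar q)\cdot\operatorname{div}M\,dx .$$
This tends to zero as $t\to0$. Indeed, $\mu_t(\overline\Omega)\le L(\bar q(0))\le\liminf_{t'\to0}L(\bar q(t'))$. Also $\operatorname{div}M$ is bounded in $L^{3/2}$, while $q-\bar q\to0$ in $L^3$.

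If $\mathcal V=\emptyset$, Gronwall's inequality finishes the proof. In general, it suffices by (7.2) to prove the claim for small $t$.

The assumptions give $\mu_0=|D\bar q(0)|$. For $x_*\in\mathcal V$, apply (2.3) with $\varphi=e^{-|x-x_*|/r}$. This yields $\mu_t(B_r(x_*))\le Cr$ for $r\ge\sqrt t$. A dyadic decomposition gives $\int\ell^{-2}d\mu_t\le Ct^{-1/2}$, and (7.2) implies
$$\int\rho\,d\mu_t\le C\sqrt t .\tag{7.3}$$

*Step 2: a large Gaussian weight.* Write $|y|=\operatorname{dist}(x,\mathcal V)/\sqrt t$. Let $g(|y|)$ be smooth, equal to $\frac3{10}|y|^2$ for $|y|\le R+1$, and constant for $|y|\ge R+2$, with $0\le g'\le\frac35|y|$. For small $t$ put
$$\mathcal E_1=t^{-1/2}\int e^g\rho\,d\mu_t,\qquad\mathcal P=t^{-1/2}\int_{\{|y|\le R_0\}}\rho\,d\mu_t .$$
By Young's inequality and (4.1),
$$\tfrac14|\psi b-2\nabla^\xi\psi|_A^2\le\tfrac34\psi^2|b|_A^2+3|\nabla\psi|^2\rho .$$
So (7.1) with $\psi^2=t^{-1/2}e^g$ and Proposition 4.3 give
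$$t\mathcal E_1'\le t^{-1/2}\int\Big[-\frac12+g'\Big(-\frac{|y|}2+\frac34g'+\frac C{1+|y|}\Big)+\frac C{(1+|y|)^2}\Big]e^g\rho\,d\mu_t .$$
Since $\frac34\cdot\frac35<\frac12$, the square bracket is at most $-\frac14$ for $|y|\ge R_0$. Here $R_0$ does not depend on $R$. We fix this $R_0$ and obtain
$$t\mathcal E_1'\le-\tfrac14\mathcal E_1+C_1\mathcal P,\tag{7.4}$$
with $C_1$ independent of $R$.

*Step 3: the expander weight.* Let $\chi(|y|)$ be a cutoff with $\chi=1$ for $|y|\le R$, $\chi=0$ for $|y|\ge R+1$, and $|\chi'|\le2$. With the pairs from Lemma 5.2, define
$$\mathcal E_2=\sum_{x_*\in\mathcal V}\int\chi^2e^f\rho^*\,d\mu_t .$$
Apply (7.1) to $(M^*,B^*)$ with $\psi=\chi e^{f/2}$. By (4.1), the integrand is at most
$$e^f\big(\chi^2\mathcal R^*+2\chi(D_t\chi)\rho^*+2\beta^*|\nabla\chi|^2\big).$$
Here $t|D_t\chi|\le C$, because $B^0-y/2$ is bounded and $\sqrt tB^*\to B^0$. The last two terms are supported in the annulus $R\le|y|\le R+1$. Lemma 5.2, 1.–2. therefore give
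$$t\mathcal E_2'\le-\tfrac\eta2\mathcal E_2+\kappa\,\mathcal E_1,\qquad\kappa=CR^4e^{(R+1)^2/4-3R^2/10}+o(1).\tag{7.5}$$

Next, integrate Lemma 5.2, 3. against $\chi^2e^fd\mu_t$. By (2.1), applied to $\chi^2h^*$, the derivative on $h^*$ can be moved to $\chi^2$. The resulting integral is supported in the annulus, where Lemma 5.2, 2. bounds it. Enlarging the constant in $\kappa$, we get
$$0\le\mathcal P\le C_2\mathcal E_2+\kappa\,\mathcal E_1,\tag{7.6}$$
with $C_2$ independent of $R$.

*Step 4: conclusion.* Since $\frac14<\frac3{10}$, we can make $\kappa$ as small as we like. To do so, first choose $R$ large and then restrict to $t\le t_0$. Put
$$\mathcal E=\mathcal E_1+\frac{4C_1C_2}\eta\,\mathcal E_2 .$$
For small $\kappa$, (7.6) gives $\mathcal E\ge\frac12\mathcal E_1$. From (7.4)–(7.6),
$$t\mathcal E'\le-\tfrac1{16}\mathcal E_1-C_1C_2\mathcal E_2\le-\tfrac\eta4\mathcal E .$$
Thus $t^{\eta/4}\mathcal E$ is nonincreasing on $(0,t_0)$. By (7.3) and Lemma 5.2, 1., the function $\mathcal E$ is bounded, so $t^{\eta/4}\mathcal E\to0$ as $t\to0$. Hence $\mathcal E\le0$, and therefore $\mathcal E_1=0$ on $(0,t_0)$. ∎

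### 7.3 Proof of Theorem 1.4 and Corollary 1.5

Consider any subsequential limit. By Theorem 7.2 and (4.3), $\mu$-almost every state is exact. So $\mu_t=|Dq(t)|$ for almost every $t$, and this measure is concentrated on $\Gamma(t)$. Since $\partial_tq=-Dq\,F$, the map $q$ is constant on each component of the complement of the space-time network.

The networks $\Gamma(t)$, $t>0$, are isotopic, and no $\Sigma$ encloses a bounded region. Hence each such component contains a cylinder over a ball that reaches down to $t=0$. As $q$ is continuous in $L^1$ and $q(0)=\bar q(0)$, we obtain $q=\bar q$.

It follows that $\mu_t(\overline\Omega)=L(\bar q(t))$ for almost every $t$, and also for $t=0$. The left side is nonincreasing and never smaller than the right side. The right side is smooth for $t>0$ and lower semicontinuous at $0$. So the two agree for all $t$ and are continuous. Monotone functions that converge pointwise to a continuous function converge uniformly. The limit does not depend on the subsequence, and (1.1) follows.

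For Corollary 1.5, suppose that convergence holds at every time $t<t_k$. Equicontinuity in $L^1$ gives $u_\varepsilon(t_k)\to a(\bar q(t_k))$. Monotonicity of the energy gives
$$\limsup_{\varepsilon\to0}E_\varepsilon(u_\varepsilon(t_k))\le\lim_{t\uparrow t_k}L(\bar q(t))=L(\bar q(t_k)).$$
The opposite inequality follows from Proposition 3.1. So Theorem 1.4 can be restarted at $t_k$. The convergence is uniform in $t$ by equicontinuity and monotonicity. ∎

### 7.4 Proof of Theorem 1.8

We have $L(\bar q_0)=\sigma\mathcal H^1(\Gamma_0)$. By Proposition 6.1 and the lower bound in Proposition 3.1, the functions $u_\varepsilon(t_\varepsilon)$ satisfy the assumptions of Theorem 1.4. Hence (1.1) holds for $u_\varepsilon(t_\varepsilon+\cdot)$. Since $t_\varepsilon\to0$, and since $\bar q$ and $L(\bar q)$ are uniformly continuous in time, the theorem follows. ∎
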